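\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\def\Z{\mathbb{Z}}
\def\N{\mathbb{N}}
\def\C{\mathbb{C}}
\def\O{\mathcal{O}}
\def\p{\mathbf{p}}
\def\q{\mathbf{q}}
\def\a{\alpha}
\def\B{\mathcal{B}}
\def\A{\mathcal{A}}
\def\LL{\mathcal{L}}
\def\sN{\mathsf{N}}
\def\sM{\mathsf{M}}
\def\mm{\mathbf{m}}
\def\ZZ{\mathbf{Z}^{>}}
\def\Hom{\mathrm{Hom}}
\def\End{\mathrm{End}}
\def\Ext{\mathrm{Ext}}
\def\Bun{\mathrm{Bun}}
\def\Coh{\mathrm{Coh}}
\def\Ch{\mathrm{Ch}}
\def\Ind{\mathrm{Ind}}
\def\ind{\mathrm{c\text{-}ind}}
\def\IC{\mathbf{IC}}
\def\red{\mathrm{red}}
\def\Kos{\mathrm{Kos}}
\newcommand{\para}[1]{\vspace{.15in}\noindent\textbf{#1}}

\newtheorem*{main}{Theorem}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{prop}[theo]{Proposition}
\numberwithin{equation}{section}
\title{Elliptic Kostka polynomials and the Fargues--Fontaine curve}
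\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{flushright}
\textit{La math\'ematique est l'art de donner\\ le m\^eme nom \`a des choses diff\'erentes.}\\
H. Poincar\'e
\end{flushright}

\tableofcontents

\section{Introduction}

In \cite{S}, Schiffmann computed the local intersection cohomology of the Harder--Narasimhan strata in the stack of vector bundles on an elliptic curve $E$. The answer is a family of polynomials $\tilde\daleth_{\p,\q}(\nu,t)\in\N[\nu,t^{\pm1}]$ indexed by pairs of convex lattice paths. They express the canonical basis of the elliptic Hall algebra of \cite{BS} in terms of ordered products of Schur functions, and a recursion of Kazhdan--Lusztig type calculates them. We call them \textit{elliptic Kostka polynomials}. (In \cite{S} the name goes to the variant in which Hall--Littlewood functions replace Schur functions.) Schiffmann expected them to be useful in representation theory. The purpose of this paper is to show that they solve a Kazhdan--Lusztig problem for $p$-adic groups.

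Let $F$ be a nonarchimedean local field with residue field $\mathbb{F}_q$, and let $\Bun_n$ be the stack of rank $n$ bundles on the Fargues--Fontaine curve of $F$. Sheaves on $\Bun_n$ form the automorphic side of the categorical local Langlands correspondence \cite{FS}. The Newton strata of $\Bun_n$ are indexed by the same polygons $b$ as the strata for $E$, and have the same codimensions $d_b$. A sheaf on a stratum is a smooth representation of a group $G_b=\prod_i GL_{m_i}(D_i)$, where the $D_i$ are division algebras over $F$. The simple perverse sheaves are the intermediate extensions of the irreducible representations of these groups \cite[\S1.2]{Ha}, and the Kazhdan--Lusztig problem asks for their stalks. At generic Langlands parameters the strata decouple (see \cite{HL}, \cite{GHILZ}). At degenerate parameters we know of no earlier formula in arbitrary rank. The usual tools, purity and the decomposition theorem, are not available on $\Bun_n$.

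We take coefficients in $\Lambda=\overline{\mathbb{F}}_\ell$, with $\ell>n$ and $q\equiv 1 \pmod \ell$. This is the situation met at Taylor--Wiles primes. We treat the most degenerate parameter, the trivial one. The corresponding representations of $G_b$ are the irreducible summands $\pi_\p$ of the space of locally constant functions on its flag variety, and they are indexed by the convex lattice paths $\p$ which run along $b$. Let $\IC_\p$ be the intermediate extension of $\pi_\p$. The intersection complexes of all Newton strata with constant coefficients are among these sheaves.

\begin{main}
Let $U$ be a finite set of polygons with the same endpoints. There is an integer $\ell_0(U)$ with the following property. If $\ell>\ell_0(U)$ and $F$ is any nonarchimedean local field with $q\equiv1\pmod\ell$, then for all $b,b'\in U$ and every path $\p$ along $b$,
$$i_{b'}^*\,\IC_\p\simeq\bigoplus_{\q\text{ along }b'}\;\bigoplus_{k\geq0}\pi_\q[k-d_{b'}]^{\oplus a^k_{\p,\q}},\qquad\text{where}\quad\sum_k a^k_{\p,\q}\,\nu^k=\tilde\daleth_{\p,\q}(\nu,1).$$
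\end{main}

We prove more (Theorem~\ref{T:main}). In the limit $\ell\to\infty$, the whole triangulated category of spherical Eisenstein sheaves on a finite open union of strata for $E$ embeds fully faithfully in the category of sheaves on $\Bun_n$, compatibly with the stratifications. So the gluing functors, the $\Ext$ groups and the global intersection Betti numbers agree as well.

\vspace{.1in}

Here are three ways of looking at this result.

\vspace{.05in}\noindent
The first is representation-theoretic. When $q=1$ in $\Lambda$, the Iwahori--Hecke algebra of $G_b$ becomes the group algebra of an affine Weyl group, and the $\pi_\p$ behave like representations of a product of symmetric groups \cite{Vi}. The theorem extends this degeneration from a single stratum to all of $\Bun_n$. In particular the stalks of $\IC_\p$ are sums of shifted irreducible representations, and their multiplicities do not depend on $F$.

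\vspace{.05in}\noindent
The second concerns symmetry. Fourier--Mukai transforms make the elliptic Kostka polynomials invariant under $SL(2,\Z)$. The Fargues--Fontaine curve has no such transforms, since its stable bundles have different division algebras of endomorphisms. Its local intersection cohomology is nevertheless $SL(2,\Z)$-invariant (Corollary~\ref{C:sl2}). This relates the stacks $\Bun_n$ for different $n$.

\vspace{.05in}\noindent
The third is through Langlands duality, and it gives the proof. Local systems on $E$ are pairs of matrices with $\phi\tau\phi^{-1}=\tau$, and tame parameters for $F$ are pairs with $\phi\tau\phi^{-1}=\tau^q$. The two derived stacks are not isomorphic. In characteristic $\ell$, however, their equations agree to high order along the locus where $\tau$ is unipotent, a coincidence familiar from Taylor's work \cite{Ta}. We use it to move coherent complexes from one stack to the other without changing the dimensions of $\Ext$ groups. The main task is to show that the resulting functor respects the strata, the cohomological degrees and the labels.

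\vspace{.1in}

Besides \cite{S}, the proof uses three large results, which we quote: the geometric Langlands equivalence \cite{GLC3}, \cite{GLC5}; Zhu's unipotent categorical local Langlands embedding with modular coefficients \cite{Zh}, which rests on \cite{Be}, \cite{BR}; and the comparison of Zhu's category with sheaves on $\Bun_n$ \cite{GHILZ}. The idea that the elliptic and the $p$-adic categories are two traces of one affine Hecke category comes from \cite{BNP}, \cite{BCHN}, \cite{LNY} and \cite{Zh}. Convex paths were attached to traces of affine braids by Gorsky and Negu\c{t} \cite{GN}. Lemma~\ref{L:trace} is a Frobenius-twisted version of a compatibility due to Bezrukavnikov, Losev and Ma \cite{BLM}. They also predict that traces of length zero elements correspond to constant sheaves on stable loci, and Step~3 of Proposition~\ref{P:strata} is a modular form of that prediction.

The result has limits. The bound $\ell_0$ is not effective, as in the first proof of Lusztig's modular conjecture for large primes. We do not interpret the variable $t$ on $\Bun_n$, and we make no claim for coefficients of characteristic zero.

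\para{Plan of the paper.} Sections~1 and~2 collect what we need about the two curves. Section~3 states the two Langlands correspondences and proves their compatibility with Hall products. Section~4 constructs the patching functor. Section~5 determines its effect on each stratum, and Section~6 deduces the theorem.

\para{Notations.} All functors are derived, $\Ext^j(A,B)=\Hom(A,B[j])$, and $\Coh$ is the bounded coherent derived category. We write $\langle A,B,\dots\rangle$ for the thick subcategory generated by some objects, and $A\sim B$ if $A$ and $B$ are isomorphic up to a shift. A finite family $(L_i)$ is \textit{orthonormal} if $\Ext^{<0}(L_i,L_j)=0$ and $\dim\Hom(L_i,L_j)=\delta_{ij}$. It is standard that $\langle L_i\rangle$ then has a bounded $t$-structure whose heart consists of the iterated extensions of the $L_i$.

\section{Reminder on vector bundles over an elliptic curve}

\para{1.1.} Put $\ZZ=\{(r,d)\in\Z^2\mid r>0\}$ and $\mu(r,d)=d/r$. A \textit{convex path} is a sequence $\p=(x_1,\dots,x_k)$ in $\ZZ$ with weakly increasing slopes, taken up to permutation of segments of equal slope. Its weight is $\sum x_i$. An \textit{HN type} is a convex path with strictly increasing slopes. The type of $\p$ is obtained by adding up segments of equal slope.

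Let $b=(\a_1,\dots,\a_s)$ be an HN type, with $\a_i$ equal to $m_i$ times a primitive vector. We set
$$W_b=\prod_i\mathfrak{S}_{m_i},\qquad m=\sum_i m_i,\qquad d_b=\sum_{i<j}\det(\a_i,\a_j).$$
A path $\p$ of type $b$ amounts to a partition of each $m_i$. It determines a Young subgroup $W_\p\subset W_b$ and an irreducible representation $S^\p$ of $W_b$. The representation $S^b$ is trivial, and $(S^\q)^{W_\p}\neq0$ if and only if $\q$ dominates $\p$. We write $b^\circ=(z_1,\dots,z_m)$ for the path of type $b$ whose segments are all primitive.

A set of HN types of weight $\a$ is \textit{open} if with each polygon it contains all those lying between that polygon and the segment $(\a)$. Every finite set lies in a finite open set.

\para{1.2.} Let $E$ be a complex elliptic curve and $\B_\a$ the stack of vector bundles of class $\a$ on $E$. It is smooth and irreducible of dimension zero. The stratum $i_b:\B^b\to\B_\a$ has codimension $d_b$. We write $j$ for the inclusion of the semistable stratum, and $\B^U$ for the open substack attached to an open set $U$.

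The product of constructible complexes of $\C$-vector spaces is $A*B=g_!f^*(A\boxtimes B)$. Here $f$ and $g$ send an exact sequence of bundles $0\to V''\to V\to V'\to0$ to $(V',V'')$ and to $V$. Put $P_x=j_!\C$ on $\B_x$, and $P_\p=P_{x_1}*\cdots*P_{x_k}$.

The direct sums of pairwise nonisomorphic stable bundles form a dense open substack of $\B^b$, which we call the regular locus. It carries a $W_b$-torsor, hence a local system for each $S^\p$. Let $\LL_\p$ be its intermediate extension to $\B^b$, placed in degree $0$ on the regular locus, and put $L_\p=i_{b!}\LL_\p$. Springer theory gives, for $\p$ of type $b$ (see \cite[5.2]{S}),
\begin{equation}\label{E:young}
P_\p\simeq\bigoplus_{\q\text{ of type }b}(S^\q)^{W_\p}\otimes L_\q .
\end{equation}
Let $\A_\a$ be the thick subcategory generated by all $L_\p$ of weight $\a$. Its $\Ext$ groups are finite-dimensional and vanish in very negative degrees.

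\begin{lem}\label{L:ell}
The $L_\p$ of a given type $b$ form an orthonormal family, and $\Ext^*(L_b,L_\p)\neq0$ for each of them. Moreover $\dim\Ext^1(P_\a,P_\a)=2$.
\end{lem}
\begin{proof}
The $\LL_\p$ are distinct simple perverse sheaves up to a common shift, so they are orthonormal. By (\ref{E:young}) for $b^\circ$, the space $\Ext^*(L_b,L_\p)$ is the multiplicity space of $S^\p$ in the cohomology of the stack of flags with stable quotients of classes $z_1,\dots,z_m$. This cohomology is $H^*(E^m)[u_1,\dots,u_m]$. Restriction to the regular locus takes the Springer action to the action by deck transformations. It is injective on $\C[u_1,\dots,u_m]$, which contains every $S^\p$ for the permutation action. It is also injective on $H^1(E^m)$, and $H^1(E^m)^{\mathfrak{S}_m}$ has dimension two.
\end{proof}

For $A\in\A_\a$ we denote by $\mathcal{H}^k(i_b^*A)$ the cohomology for the $t$-structure defined by the $\LL_\p$. On the regular locus it is the ordinary cohomology sheaf, and it vanishes if and only if it vanishes there.

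\para{1.3.} Let $\mathbb{P}_\p$ be the intermediate extension of $\LL_\p[-d_b]$ to $\B_\a$. Define integers $a^k_{\p,\q}$ by $\sum_ka^k_{\p,\q}\nu^k=\tilde\daleth_{\p,\q}(\nu,1)$.

\begin{theo}[{\cite[6.3, 6.4]{S}}]\label{T:S}
For every $b'$ we have
$$i_{b'}^*\mathbb{P}_\p\simeq\bigoplus_{\q\text{ of type }b'}\bigoplus_{k}\LL_\q[k-d_{b'}]^{\oplus a^k_{\p,\q}}.$$
\end{theo}

This is proved in \cite{S} over finite fields, with polynomials independent of the curve. The statement over $\C$ follows by specialization \cite[\S6]{BBD}.

Let $U$ be finite and open. We regard complexes on $\B^U$ as complexes on $\B_\a$ by extending them by zero. By Theorem~\ref{T:S}, the $\mathbb{P}_\p|_{\B^U}$ and the $L_\p$ with type in $U$ generate the same category. It is therefore stable under Verdier duality on $\B^U$, so it also contains the complexes $(i_{b*}\LL_\p)|_{\B^U}$.

\para{1.4.} A primitive vector $z$ of rank at least two can be written $z=x+y$ with $x,y\in\ZZ$ and $\det(x,y)=1$. We call $(x,y)$ its \textit{Farey pair}. It is an HN type of codimension one.

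\begin{lem}\label{L:farey}
We have $P_z\in\langle P_x*P_y,\;P_y*P_x\rangle$. Hence $\A_\a$ is contained in the category $\A'_\a$ generated by the products $P_{(1,d_1)}*\cdots*P_{(1,d_n)}$ of weight $\a$.
\end{lem}
\begin{proof}
Put $b=(x,y)$, so that $P_x*P_y=i_{b!}\C$. For stable bundles $V_x,V_y$ of classes $x,y$ we have $\Hom(V_y,V_x)=0$ and $\dim\Ext^1(V_y,V_x)=1$, and the nonsplit extension is stable \cite[1.1]{S}. So the stack of extensions defining $P_y*P_x$ is a line bundle. Its zero section maps to $\B^b$ with fibres $\mathbb{A}^1$. The complement is a $\mathbb{G}_m$-gerbe over $E\times E$, and its map to $\B^{(z)}$ is a base change of the addition $E\times E\to E$. We get a triangle
$$P_z\otimes H^*(E)\to P_y*P_x\to (P_x*P_y)[-2].$$
This proves the first claim. The second follows by induction on the rank and (\ref{E:young}).
\end{proof}

\begin{lem}\label{L:link}
Let $\q$ have type $(\a)$. For every $b$ we have $\mathcal{H}^{<0}(i_b^*j_*\LL_\q)=0$ and $\mathcal{H}^0(i_b^*j_*\C)\neq0$. There is a type $b_0$ such that $\mathcal{H}^0(i_{b_0}^*j_*\LL_\q)=0$ for all $\q\neq(\a)$.
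\end{lem}
\begin{proof}
The first two claims hold because $\LL_\q$ lies in degrees $\geq0$ and the semistable locus is dense. Let $V$ be a bundle of class $\a$ which is a sum of $m$ copies of one stable bundle. Choosing line subbundles of more and more negative degrees, we find a full flag of $V$ whose quotients have distinct degrees. Let $b_0$ be the type of $\mathrm{gr}\,V$. Since $W_{b_0}$ is trivial, $\mathcal{H}^0(i_{b_0}^*j_*\LL_\q)$ is a local system. It is the restriction of the underived direct image $\mathcal{G}$ of the local system $S^\q$ from the regular semistable locus.

If $\q\neq(\a)$, the stalk of $\mathcal{G}$ at $V$ is $(S^\q)^{\mathfrak{S}_m}=0$. A section of $\mathcal{G}$ on a connected open subset of a smooth chart vanishes as soon as one of its germs does. Since $V$ specializes to $\mathrm{gr}\,V$, the stalk at $\mathrm{gr}\,V$ is zero too.
\end{proof}

\section{Reminder on the Fargues--Fontaine curve}

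\para{2.1.} From now on $\ell>n$, $q\equiv1\pmod\ell$ and $\Lambda=\overline{\mathbb{F}}_\ell$. We choose $\sqrt q=1$ in $\Lambda$, so that all modulus characters are trivial.

The connected components $\Bun_\a$ of $\Bun_n$ are indexed by the classes $\a=(n,d)$. They are stratified by HN types, open sets of types give open substacks $\Bun^U$, and the semistable stratum is dense \cite[III, IV.1]{FS}. We use the letters $i_b$ and $j$ again. The derived category of the stratum $b$ is the derived category $D(G_b)$ of smooth $\Lambda$-representations of $G_b=\prod_iGL_{m_i}(D_i)$. \textit{We regard $D(G_b)$ as a full subcategory of $D(\Bun_n)$ by means of $i_{b!}$.}

A complex $X$ is perverse if $i_b^*X$ lies in degrees $\leq d_b$ and $i_b^!X$ lies in degrees $\geq d_b$, for all $b$. The intermediate extension of a representation $\pi$ of $G_b$ is characterized by three conditions. It is supported on the closure of the stratum $b$, it restricts to $\pi[-d_b]$ there, and both inequalities are strict on all other strata.

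\para{2.2.} Let $I_b$ be an Iwahori subgroup of $G_b$, and put $\sN_b=\ind_{I_b}^{G_b}\Lambda$. For an unramified character $\psi$ of a minimal Levi subgroup, let $\Ind\,\psi$ be the principal series. Call a representation \textit{unipotent} if each of its irreducible subquotients occurs in some $\Ind\,\psi$. We use the following known facts.

\vspace{.05in}\noindent
\textbf{a)} $\End(\sN_b)=\Lambda[\Z^m\rtimes W_b]$. The representation $\sN_b$ is unipotent, and it is parabolically induced from the universal unramified character $\Lambda[\Z^m]$.

\vspace{.05in}\noindent
\textbf{b)} Each $\Ind\,\psi$ is semisimple, and $\pi\mapsto\pi^{I_b}$ is a bijection from irreducible unipotent representations to simple $\Lambda[\Z^m\rtimes W_b]$-modules.

\vspace{.05in}\noindent
\textbf{c)} For $k\leq n$ and $Q$ a power of $q$, every simple module in a unipotent $\ell$-block of $GL_k(\mathbb{F}_Q)$ is a summand of the permutation module on full flags.

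\vspace{.05in}\noindent
See \cite{Vi} for split groups, \cite{MS} for inner forms, and \cite{Da} for the induced model of $\sN_b$. The point is that cuspidal non-supercuspidal constituents of these principal series first appear for $GL_\ell$.

Let $\pi_\p$ correspond to the module $S^\p$ with trivial action of $\Z^m$, and let $\IC_\p$ be its intermediate extension. The $\pi_\p$ are the irreducible summands of $\Ind\,1$, and $\pi_b$ is trivial. Let $K_\p$ be a parahoric subgroup with Weyl group $W_\p$, and put $\sM_\p=\ind_{K_\p}^{G_b}\Lambda$. This is the summand of $\sN_b$ cut out by the symmetrizer of $W_\p$, so
\begin{equation}\label{E:Kfixed}
\Hom(\sM_\p,\pi_\q)=(S^\q)^{W_\p}.
\end{equation}
By a) and b), every irreducible unipotent representation lies in $\langle\sN_b\rangle$. Every nonzero unipotent representation has a nonzero $I_b$-fixed vector, because $I_b$ is an extension of a finite $\ell$-group by a group of pro-order prime to $\ell$.

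\begin{lem}\label{L:rep}
Let $\pi\subset\Ind\,\psi$ and $\pi'\subset\Ind\,\psi'$ be irreducible.
\begin{enumerate}
\item[i)] If $\Ext^*(\pi,\pi')\neq0$ then $\psi'\in W_b\psi$.
\item[ii)] If $G_b=GL_m(D)$ and $\dim\Ext^1(\pi,\pi)\leq2$, then $\psi$ is $W_b$-invariant.
\end{enumerate}
\end{lem}
\begin{proof}
A uniformizer of $D$ acts on $H^*(\O_D^\times,\Lambda)$ by powers of $q$, hence trivially. So a nontrivial unramified character of $D^\times$ has no cohomology. Now i) follows from Frobenius reciprocity and the geometric lemma.

Suppose that $\psi$ is not invariant. After conjugation, its stabilizer is the Weyl group of a standard Levi subgroup $L$ with $k\geq2$ blocks. By b), $\pi$ is induced from an irreducible summand $\rho$ of the principal series of $L$. By the geometric lemma and i) for $L$, we have $\Ext^1(\pi,\pi)=\Ext^1_L(\rho,\rho)$. Twisting $\rho$ by smooth homomorphisms $L\to(\Lambda,+)$ produces self-extensions. These homomorphisms form a space of dimension $2k$, because $\ell$ divides $q-1$. A nonzero one is nonzero on the centre of $L$, because $\ell>n$, and so it gives a nonsplit extension. Thus $\dim\Ext^1(\pi,\pi)\geq4$.
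\end{proof}

\para{2.3.} The decompositions of the categories $D(G_b)$ into a unipotent part and a complement come from a direct sum decomposition of $D(\Bun_n)$. Indeed, the central idempotents of \cite[IX.5]{FS} split off the depth zero part, since the Fargues--Scholze parameters of inner forms of $GL_n$ are the usual ones (\cite{HKW}, \cite{LH}). The depth zero part is decomposed in \cite{Zh} and \cite{GHILZ}. In particular, if all stalks of $X$ have unipotent cohomology, so do all the complexes $i_b^!X$.

\section{Spectral descriptions}

\para{3.1.} Let $H$ be $G=GL_n$, a block upper triangular parabolic subgroup $P$, or its Levi quotient $M$. Its Lie algebra $\mathfrak{h}$ is an algebra of matrices. Over any base ring, let $Z^q_H$ be the quotient by $H$ of the derived zero fibre of
$$H\times H\to\mathfrak{h},\qquad(\phi,\tau)\mapsto\phi\tau\phi^{-1}\tau^{-q}-1.$$
This is the derived fixed point stack of $\tau\mapsto\tau^q$ on the adjoint quotient stack $H/H$. We allow $q=1$, and write $Z^q_n$ when $H=GL_n$. The maps $f:Z_P^q\to Z_M^q$ and $g:Z^q_P\to Z^q_G$ define an associative product $\mathcal{F}*\mathcal{G}=g_*f^*(\mathcal{F}\boxtimes\mathcal{G})$ on coherent complexes.

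Let $\mathcal{Z}_n=\O(G)^G$, acting on $\Coh(Z^q_n)$ through functions of $\phi$. Let $\mm=(a_1,\dots,a_n)$ be the ideal generated by the nonleading coefficients of the characteristic polynomial of $\phi-1$. An object is \textit{torsion} if $\mm$ acts nilpotently on it.

\para{3.2.} Let $\mathcal{C}_n\subset\Coh(Z^1_{n,\C})$ consist of the complexes supported on pairs of unipotent matrices.

\begin{theo}\label{T:GLC}
There are exact fully faithful functors $\mathbb{L}_E:\A'_{(n,d)}\to\mathcal{C}_n$ such that $\mathbb{L}_E(A*B)\sim\mathbb{L}_E(A)*\mathbb{L}_E(B)$. Up to a shift, $\mathbb{L}_E(P_{(1,d)})$ is the skyscraper sheaf of weight $d$ at $(1,1)$.
\end{theo}
\begin{proof}
The geometric Langlands functor is an equivalence from $D$-modules on the stack of bundles to ind-coherent sheaves with nilpotent singular support on the stack of local systems \cite{GLC5}. It intertwines the two products up to shifts \cite[Thm.~14.2.2]{GLC3}; the translation in that theorem is trivial because $\omega_E\simeq\O_E$. In rank one it is geometric class field theory. By the Riemann--Hilbert correspondence, the completion of the stack of $H$-local systems along the unipotent ones is the completion of $Z^1_H$ along unipotent pairs, compatibly for $H=G,P,M$ \cite[\S4]{AGKRRV}. So we may work on the $Z^1_H$.

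Let $\Psi$ be right adjoint to the inclusion of sheaves with nilpotent singular support in all ind-coherent sheaves. It is fully faithful on $\Coh$ \cite[\S4.4]{AG}, and $P_{(1,d)}$ corresponds to $\Psi$ of the skyscraper. It therefore suffices to show that $\Psi$ commutes with $g_*f^*$.

The algebra $\mathrm{Sym}(\mathfrak{h})$, with $\mathfrak{h}$ in degree two, acts by cohomology operators on non-equivariant $\Ext$ groups over the zero fibre, and singular support is support for this action \cite[\S\S5, 9]{AG}. For $\mathcal{F}$ on $Z^1_M$, the cone of $\Psi\mathcal{F}\to\mathcal{F}$ is a \v{C}ech complex. On each of its terms $\mathcal{G}$, some homogeneous $u\in\mathrm{Sym}^{>0}(\mathfrak{m})^M$ acts invertibly. Since $g_*f^*$ preserves nilpotent singular support \cite[\S13.2]{AG}, we need only prove that $\Ext^*(\mathcal{E},g_*f^*\mathcal{G})=0$ for coherent $\mathcal{E}$ with nilpotent singular support.

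Factor $g$ as $Z^1_P\xrightarrow{e}Z'\xrightarrow{h}Z^1_G$, where $Z'$ is the quotient by $P$ of the zero fibre of $P\times P\to\mathfrak{g}$. The map $h$ has finite Tor-dimension. So our group is computed by the $P$-cohomology of the non-equivariant group $\mathsf{E}=\Ext^*(h^*\mathcal{E},e_*f^*\mathcal{G})$, which is a module over $\mathrm{Sym}(\mathfrak{g})$. Identify $\mathfrak{g}^*$ with $\mathfrak{g}$. Because of its first argument, $\mathsf{E}$ is supported on the nilpotent cone. Because of the second, $\mathfrak{p}\subset\mathfrak{g}$ acts through $\mathfrak{m}$. Thus $\mathsf{E}$ is a module over the functions on $\mathfrak{p}$, the annihilator of the nilradical, and $u$ acts by its pullback to $\mathfrak{p}$. This function vanishes on nilpotent elements. Hence $u$ is both invertible and locally nilpotent on $\mathsf{E}$, and $\mathsf{E}=0$.
\end{proof}

\para{3.3.} Let $\mathcal{H}_n$ be the monoidal category of Iwahori-equivariant constructible $\Lambda$-complexes on the affine flag variety of $GL_n$ over $\breve F$. Let $\Delta_w,\nabla_w$ be its standard and costandard objects, for $w\in\widetilde W_n=\Z^n\rtimes\mathfrak{S}_n$. The rule $T_w\mapsto\nabla_w$ attaches an invertible object $\nabla_\beta$ to each element $\beta$ of the extended affine braid group $\mathfrak{B}_n$. This group is generated by the $T_s$ for finite simple reflections $s$ and by commuting elements $\theta_\lambda$, where $\theta_\lambda=T_{t^\lambda}$ if $\lambda_1\leq\dots\leq\lambda_n$.

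Affine Deligne--Lusztig induction \cite[\S4]{Zh} sends $\mathcal{H}_n$ to sheaves on the stack of isocrystals. The main theorem of \cite{GHILZ} identifies the latter category with $D(\Bun_n)$. It takes $*$-extension from a Newton stratum to $i_{b!}$, up to a shift and a modulus character. Let $\Ch:\mathcal{H}_n\to D(\Bun_n)$ be the composite, and $\mathcal{D}_n$ the thick subcategory generated by its image. Objects of $\mathcal{D}_n$ are bounded and have unipotent stalks.

On the dual side, over $\Lambda$, let $X_G$ be the stack of unipotent automorphisms with an invariant full flag, and put $St_G=X_G\times_{G/G}X_G$. The pullback of $St_G$ along the graph of $\tau\mapsto\tau^q$ on $X_G$ is $\widetilde Z_G=X_G\times_{G/G}Z^q_G$. Let $\mathcal{T}_G$ be pullback followed by pushforward along $St_G\leftarrow\widetilde Z_G\to Z^q_G$. The smooth stack $X_G$ has trivial canonical bundle, so $*$- and $!$-pullback give the same functor up to a shift.

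\begin{theo}[{\cite[\S4, Thms.~1.7, 5.1, 5.4]{Zh}, with \cite{BR}, \cite[\S4]{He}, \cite{GHILZ}}]\label{T:Zhu}\hfill
\begin{enumerate}
\item[a)] $\Ch(\nabla_\beta)$ depends only on the conjugacy class of $\beta$.
\item[b)] Let $w\in\widetilde W_n$ be straight, that is $l(w^k)=k\,l(w)$ for all $k\geq1$, and let $b$ be its Newton polygon. Let $J$ be a set of simple reflections such that $W_J$ is finite, $wJw^{-1}=J$ and $w$ is shortest in $W_Jw$. Let $K\subset G_b$ be the corresponding parahoric subgroup. For $u\in W_J$, let $Y_u$ be the Deligne--Lusztig variety of its reductive quotient. Then
$$\Ch(\nabla_{uw})\sim\ind_K^{G_b}R\Gamma(Y_u,\Lambda).$$
\item[c)] There is a monoidal equivalence $\mathbb{B}:\mathcal{H}_n\to\Coh(St_G)$. Up to shifts, it sends $\nabla_{\theta_\lambda}$ to the line bundle $\O(\lambda)$ on the diagonal, and it sends $\nabla_s$, for a finite simple reflection $s$, to the usual braid kernel. This kernel is a line bundle on the reduced locus where the two flags differ at most in step $s$, given by the same formula for all $n$.
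\item[d)] There is an exact fully faithful functor $\mathbb{L}_F:\mathcal{D}_n\to\Coh(Z^q_{n,\Lambda})$ with $\mathbb{L}_F\circ\Ch\sim\mathcal{T}_G\circ\mathbb{B}$.
\end{enumerate}
\end{theo}

\noindent\textbf{Remark.} Sign conventions vary in the references. In Theorems~\ref{T:GLC} and~\ref{T:Zhu} we dualize bundles if necessary, so that degree $d$ corresponds to weight $d$. In both theorems, extension by zero from an unstable stratum corresponds to the chamber of weights which are semiample on the flag variety. For upper triangular matrices this is the chamber $\lambda_1\leq\dots\leq\lambda_n$.

\para{3.4.} For $\beta_i\in\mathfrak{B}_{n_i}$ and $n=\sum n_i$, let $\beta_1\sqcup\dots\sqcup\beta_k\in\mathfrak{B}_n$ be the image of $(\beta_i)$ under the homomorphism $T_s\mapsto T_s$, $\theta_\lambda\mapsto\theta_\lambda$.

\begin{lem}\label{L:trace}
The categories $\mathbb{L}_F(\mathcal{D}_n)$ are closed under $*$. For the resulting product on the $\mathcal{D}_n$ we have
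$$\Ch(\nabla_{\beta_1})*\cdots*\Ch(\nabla_{\beta_k})\sim\Ch(\nabla_{\beta_1\sqcup\dots\sqcup\beta_k}).$$
\end{lem}
\begin{proof}
We have $X_G=X_M\times_{M/M}P/P$. Put
$$St_P=X_G\times_{P/P}X_G=St_M\times_{M/M}P/P.$$
It has a smooth map $a$ to $St_M$ and a closed embedding $c$ in $St_G$. The functor $\iota=c_*a^*$ is monoidal, because $a$ is a base change of groupoids and $c$ is a morphism of groupoids over $X_G$. It preserves the kernels listed in Theorem~\ref{T:Zhu}~c). So it takes $\boxtimes_i\mathbb{B}(\nabla_{\beta_i})$ to $\mathbb{B}(\nabla_{\beta_1\sqcup\dots\sqcup\beta_k})$, up to a shift.

The pullback of $St_P$ along the graph of $\tau\mapsto\tau^q$ is
$$X_G\times_{P/P}Z^q_P=\widetilde Z_M\times_{Z^q_M}Z^q_P.$$
Two applications of base change now give $\mathcal{T}_G\circ\iota\simeq g_*f^*\circ\mathcal{T}_M$. Both claims follow.
\end{proof}

\begin{prop}\label{P:products}\hfill
\begin{enumerate}
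\item[i)] If $b^\circ=(z_1,\dots,z_m)$ then $\sN_{z_1}*\cdots*\sN_{z_m}\sim\sN_b$.
\item[ii)] If $(x,y)$ is the Farey pair of $z$, then $\sN_y*\sN_x\in\langle\sN_z,\sN_{(x,y)}\rangle$.
\item[iii)] If $\p=(x_1,\dots,x_k)$ is convex, then $\sM_{x_1}*\cdots*\sM_{x_k}$ is either zero or a shift of $\sM_\p$.
\end{enumerate}
\end{prop}
\begin{proof}
The group $\mathfrak{B}_n$ is the fundamental group of $\{v\in\C^n\mid v_i-v_j\notin\Z\}/\widetilde W_n$. Let $v$ be a real point in the alcove $h(\mathbf{a})$, where $\mathbf{a}$ is the base alcove, and let $w\in\widetilde W_n$. Consider a loop whose real part is the segment from $v$ to $w(v)$. Call a crossing of a wall \textit{positive} if the imaginary part of the corresponding root has the same sign as the velocity of its real part. If all crossings are positive, the loop is conjugate to $T_{w'}$ with $w'=h^{-1}wh$. If all are negative, it is conjugate to $T_{w'^{-1}}^{-1}$.

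The braid $\theta_\lambda$ is a segment pushed in an imaginary direction with increasing coordinates. Checking on generators, we see that $\beta_1\sqcup\dots\sqcup\beta_k$ is obtained by running the loops $\beta_j$ simultaneously, after translating them by $\sqrt{-1}\,\eta_j$ with $\eta_1\ll\dots\ll\eta_k$.

Let $x_1,\dots,x_k\in\ZZ$, with $x_j$ equal to $k_j$ times a primitive vector of rank $r_j$. Let $w_j\in\widetilde W_{k_jr_j}$ be the element of length zero with the degree of $x_j$. Let $v_j$ be a point of the closed base alcove whose coordinates are $c_j+i/r_j$ for $0\leq i<r_j$, each taken $k_j$ times. Then $w_j$ adds $\mu(x_j)$ to every coordinate of $v_j$. The stabilizer of $v_j$ is $(\mathfrak{S}_{k_j})^{r_j}$, and $w_j$ permutes its factors cyclically. Let $u_j$ be a Coxeter element of the first factor, and put $\beta_j=T_{u_jw_j}$. By Theorem~\ref{T:Zhu}~b),
$$\Ch(\nabla_{\beta_j})\sim C_j:=\ind_{K_{x_j}}^{G_{x_j}}R\Gamma(Y_{u_j},\Lambda),$$
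where $Y_{u_j}$ is the Coxeter variety of $GL_{k_j}(\mathbb{F}_{q^{r_j}})$. It is connected.

Choose the $c_j$ with irrational differences. Put $v=(v_j)$, $w=(w_j)$ and $u=(u_j)$. Call a wall \textit{internal} if it involves a single block. Let $v'\in h(\mathbf{a})$ be very close to $v$ and inside the product of the base alcoves of the blocks. No internal wall separates $v'$ from $w^i(v')$. The other walls separating them are those met by the segment $[v,w^i(v)]$, which passes through $w(v),w^2(v),\dots$. Hence $w'=h^{-1}wh$ is straight, with slopes $\mu(x_j)$. The stabilizer of $h^{-1}(v)$ is a standard parabolic subgroup $W_J$. Since $w$ preserves the set of walls through $v$, and the side of each on which $v'$ lies, $(w',J)$ satisfies the hypotheses of Theorem~\ref{T:Zhu}~b).

Suppose that $\p=(x_1,\dots,x_k)$ is convex of type $b$. The segment from $v'$ to $uw(v')$ meets no wall between two distinct blocks of the same slope. Between blocks $j<j'$ of different slopes, the velocity is close to $\mu(x_{j'})-\mu(x_j)>0$ and the imaginary part is close to $\eta_{j'}-\eta_j>0$. So all crossings of $\beta_1\sqcup\dots\sqcup\beta_k$ are positive, and this braid is conjugate to $T_{h^{-1}uwh}$. By Lemma~\ref{L:trace} and Theorem~\ref{T:Zhu},
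\begin{equation}\label{E:cable}
C_1*\cdots*C_k\sim\ind_{K_\p}^{G_b}R\Gamma\Big(\prod_jY_{u_j},\Lambda\Big).
\end{equation}
For $\p=b^\circ$ the varieties are points, and we obtain i).

For iii), use i) to shift the product so that $\sN_{x_1}*\cdots*\sN_{x_k}=\sN_b$. The cohomology of $Y_{u_j}$ lies in unipotent blocks. So by 2.2~c), each $H^i(C_j)$ has a finite filtration by summands of $\sN_{x_j}$. A product of such representations lies in degree $0$. Hence the left side of (\ref{E:cable}) lies in degrees $\geq0$, and its $H^0$ is $\sM_{x_1}*\cdots*\sM_{x_k}$. If this is nonzero, it equals the lowest cohomology of the right side, which is $\sM_\p$.

For ii), take $(x_1,x_2)=(y,x)$. Now all crossings are negative, so $\sN_y*\sN_x\sim\Ch(\Delta_{w'})$. Here $w'$ is straight of length $d_{(x,y)}=1$. Write $w'=s\omega$ with $l(\omega)=0$. Then $\Delta_{w'}\in\langle\nabla_{w'},\nabla_\omega\rangle$, and $\Ch$ sends these two generators to shifts of $\sN_{(x,y)}$ and $\sN_z$.
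\end{proof}

\section{Patching}

\para{4.1.} Fix a sequence of pairs $(\ell_\kappa,F_\kappa)$, $\kappa\in\N$, with $\ell_\kappa\to\infty$ and $q_\kappa\equiv1\pmod{\ell_\kappa}$. As in Scholze's form of the patching method \cite{Sc}, we fix a nonprincipal ultrafilter $\mathfrak{U}$ on $\N$. ``For almost all $\kappa$'' means for all $\kappa$ in some member of $\mathfrak{U}$.

The ultraproduct of the fields $\Lambda_\kappa$ is algebraically closed, has characteristic zero, and has the cardinality of the continuum. We identify it with $\C$. Each finitely generated subring $R\subset\C$ then has homomorphisms $R\to\Lambda_\kappa$ for almost all $\kappa$ which induce the inclusion, and two such systems agree for almost all $\kappa$. In an ultraproduct $\prod_\mathfrak{U}$ of categories, objects are sequences of objects, and morphisms are sequences of morphisms up to equality for almost all $\kappa$.

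\begin{prop}\label{P:patch}
There are exact $\C$-linear functors
$$\red=(\red_\kappa):\mathcal{C}_n\to\textstyle\prod_\mathfrak{U}\Coh(Z^{q_\kappa}_{n,\Lambda_\kappa})$$
with the following properties.
\begin{enumerate}
\item[i)] They commute with $*$, their values are torsion objects, and for $n=1$ they preserve the skyscraper of weight $d$ at $(1,1)$.
\item[ii)] Suppose that all the spaces $\Ext^j(\mathcal{F},\mathcal{G})$ are finite-dimensional. Then for almost all $\kappa$,
$$\dim\Ext^j(\red_\kappa\mathcal{F},\red_\kappa\mathcal{G})=\dim\Ext^j(\mathcal{F},\mathcal{G})\quad\text{for all }j\in\Z.$$
\end{enumerate}
\end{prop}

\begin{proof}
\textit{Step 1. Construction.} Let $Y\subset H$ be an invariant closed subscheme on which $(\tau-1)^e=0$ for some $e$. Let $Z_Y$ be the derived base change of $Z^1_H$ to $\tau\in Y$. In characteristic $\ell\geq e$ we have $\tau^\ell=1$ on $Y$. If $\ell$ divides $q-1$, the equations of $Z^1_H$ and $Z^q_H$ are then identical on $H\times Y$. So $Z_Y$ is also the base change of $Z^q_H$, and it embeds in both stacks.

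For $H=G$, let $c_1,\dots,c_n$ be the nonleading coefficients of the characteristic polynomial of $\tau-1$. They define a flat map $G\to\mathbb{A}^n$. By the Cayley--Hamilton theorem, the subschemes $Y_a=\{c_1^a=\dots=c_n^a=0\}$ are of the above kind with $e=an^2$, and they are cofinal. Write $Z_a=Z_{Y_a}$.

The category of coherent complexes on $Z^1_{n,\C}$ supported where $\tau$ is unipotent is the colimit of the $\Coh(Z_{a,\C})$ \cite[\S7]{GR}. Each of these is the colimit of the $\Coh(Z_{a,R})$ over the smooth finitely generated subrings $R\subset\C$. We define $\red_\kappa$ on $\Coh(Z_{a,R})$, for almost all $\kappa$, as base change to $\Lambda_\kappa$ followed by pushforward to $Z^{q_\kappa}_n$. This is compatible with enlarging $a$ and $R$, so it defines $\red$. It commutes with multiplication by the $a_i$, so its values are torsion. The claim on skyscrapers is clear.

For the product, take $Y_M=Y_a\times Y_{a'}\subset M$. Let $Y_P$ be its preimage in $P$, and choose $Y_G=Y_{a''}$ containing $Y_P$. The diagram $Z_{Y_M}\leftarrow Z_{Y_P}\to Z_{Y_G}$ is defined over $R$. It maps to $Z^1_M\leftarrow Z^1_P\to Z^1_G$ over $\C$, and to $Z^{q_\kappa}_M\leftarrow Z^{q_\kappa}_P\to Z^{q_\kappa}_G$ over $\Lambda_\kappa$ for almost all $\kappa$. In both cases the left square is cartesian. So both products are computed by pull-push along this one diagram, which proves i).

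\vspace{.05in}
\textit{Step 2. From $\C$ to $\Lambda_\kappa$, with $q=1$.} Choose models of $\mathcal{F},\mathcal{G}$ on $Z_{a,R}$ and push them to $Z^1_{n,R}$. Let $\mathsf{E}$ be their total $\Ext$ group on the zero fibre, computed without equivariance. By Gulliksen's theorem \cite{Gu}, it is a finitely generated graded $G$-equivariant module over $A=R[G\times G]\otimes\mathrm{Sym}(\mathfrak{g})$. After localizing $R$ it is $R$-flat, so its formation commutes with base change.

The ring $A_\C$ is regular and $G$ is reductive. Hence $\mathsf{E}_\C$ has a finite resolution $Q_\bullet$ by graded equivariant summands of modules $A_\C\otimes V$, with $V$ finite-dimensional. After enlarging $R$, this resolution is defined and exact over $R$, with each $V$ a sum of dual Weyl modules. The modules $A\otimes V$ have good filtrations (\cite{Do}, \cite[II.4, B]{Ja}). So they have no higher $G$-cohomology, and their invariants commute with base change.

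It follows that $Q_\bullet^G\otimes_R\Lambda_\kappa$ computes $H^*(G,\mathsf{E}\otimes_R\Lambda_\kappa)$. The terms of $Q^G_\bullet$ are finite modules over the finitely generated $R$-algebra $A^G$. By generic freeness we may assume that these terms and their homology are $R$-free. Then $H^{>0}(G,\mathsf{E}\otimes_R\Lambda_\kappa)=0$, and the invariants have the same dimension as over $\C$ in every degree. So the $\Ext$ groups on $Z^1_{n,\Lambda_\kappa}$ and on $Z^1_{n,\C}$ have the same dimensions.

\vspace{.05in}
\textit{Step 3. From $q=1$ to $q=q_\kappa$.} This is a version of Shamash's change of rings formula \cite{Sh}. Work over $\Lambda=\Lambda_\kappa$ with $\ell_\kappa\geq2an^2$, and let $Z$ be either $Z^1_n$ or $Z^{q_\kappa}_n$. Put $S=\Lambda[c_1,\dots,c_n]$ and $S_a=S/(c_1^a,\dots,c_n^a)$. The stacks $Z_a\subset Z_{2a}$ are the base changes of $Z$ to $S_a$ and $S_{2a}$, and they do not depend on the choice of $Z$.

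For $\mathcal{F},\mathcal{G}$ on $Z_a$, the complex $C=R\Hom_Z(\mathcal{F},\mathcal{G})$ is a module over the derived tensor product $B=S_a\otimes_SS_a$. Sheaves on $Z_{2a}$ are $S_{2a}$-modules in sheaves on $Z$. Therefore
$$R\Hom_{Z_{2a}}(\mathcal{F},\mathcal{G})=R\Hom_{S_{2a}\otimes_SS_{2a}}(S_{2a},C)=R\Hom_B(S_a\otimes_{S_{2a}}S_a,\,C).$$
Resolve $S_a$ over $S_{2a}$ by adjoining exterior variables $\eta_i$ and divided power variables $\gamma_i$, with $d\eta_i=c_i^a$ and $d\gamma_i=c_i^a\eta_i$. The differential vanishes after tensoring with $S_a$, and $B$ is the exterior algebra on the $\eta_i$ over $S_a$. Thus $S_a\otimes_{S_{2a}}S_a$ is free over $B$ on the divided monomials in the $\gamma_i$. We obtain
$$\sum_j\dim\Ext^j_{Z_{2a}}(\mathcal{F},\mathcal{G})\,T^j=(1-T^2)^{-n}\sum_j\dim\Ext^j_Z(\mathcal{F},\mathcal{G})\,T^j.$$
All these groups vanish for $j\ll0$. The left side is independent of $Z$, and its coefficients are finite by Step~2. This proves ii).
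\end{proof}

\para{4.2.} In rank one, $\mathbb{L}_F(\sN_{(1,d)})$ is a shift of the structure sheaf of $\{\tau=1\}$ in weight $d$. The skyscraper at $(1,1)$ is the cone of $\phi-1$ on this sheaf. By Theorem~\ref{T:GLC}, Lemma~\ref{L:trace} and Proposition~\ref{P:patch}, we may therefore define
$$\Theta_0=\mathbb{L}_F^{-1}\circ\red\circ\mathbb{L}_E:\A'_{(n,d)}\to\textstyle\prod_\mathfrak{U}\mathcal{D}_n.$$
This functor is exact, commutes with $*$ up to shifts, takes torsion values, and preserves the dimensions of all $\Ext$ groups.

\section{Comparison of the strata}

In this section we drop the index $\kappa$. Each assertion involves finitely many objects and is meant for almost all $\kappa$.

\para{5.1.} We first show that $\Theta_0$ respects the stratifications.

\begin{prop}\label{P:strata}
For each HN type $b$ there are an integer $s_b$ and pairwise nonisomorphic irreducible unipotent representations $\Pi_\q$ of $G_b$, indexed by the paths of type $b$, such that $\Theta_0(L_\q)\simeq\Pi_\q[-s_b]$. Moreover:
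\begin{enumerate}
\item[a)] Every torsion object of $\langle\sN_b\rangle$ lies in the category generated by the $\Pi_\q$.
\item[b)] Let $X\in\mathcal{D}_n$ be torsion. If $i_b^!X$ is nonzero and its lowest cohomology is in degree $c$, then $\Ext^c(\Pi_\q,X)\neq0$ for some $\q$.
\end{enumerate}
\end{prop}

\begin{proof}
\textit{Step 1.} Let $z$ be primitive of rank $r$. Then $G_z=D^\times$ and $\End(\sN_z)=\Lambda[\xi^{\pm1}]$. The maximal ideals of this ring correspond to the unramified characters of $D^\times$. We claim that \textit{at most one of them lies over $\mm\subset\mathcal{Z}_r$.}

A scalar $t\in\Lambda^\times$ acts on $Z^q_r$ and $\widetilde Z_G$ by $\phi\mapsto t\phi$. The map $\widetilde Z_G\to St_G$ is invariant up to isomorphism, because scalars preserve every flag. Hence $t^*\mathbb{L}_F(\sN_z)\simeq\mathbb{L}_F(\sN_z)$. Since $\Lambda[\xi^{\pm1}]$ is commutative, we obtain a well-defined action of $\Lambda^\times$ on it, and $\mathcal{Z}_r\to\Lambda[\xi^{\pm1}]$ is equivariant. The group $\Lambda^\times$ is divisible, so the action is $\xi\mapsto\epsilon(t)\xi$ for an endomorphism $\epsilon$ of $\Lambda^\times$.

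Suppose that some maximal ideal lies over $\mm$. The stabilizer of $\mm$ is trivial, so $\epsilon$ is injective. It is then bijective, as $\Lambda^\times$ is a union of finite $\epsilon$-stable subgroups. So $\Lambda^\times$ permutes the maximal ideals transitively, and only one of them lies over $\mm$.

\vspace{.05in}
\textit{Step 2.} Let $b^\circ=(z_1,\dots,z_m)$. We prove the proposition for $b$ under the assumption that \textit{each $\Theta_0(P_{z_i})$ is a shift of an unramified character $\chi_i$ of $G_{z_i}$.}

By Proposition~\ref{P:products}~i), the ring $R=\bigotimes_i\End(\sN_{z_i})=\Lambda[\xi_1^{\pm1},\dots,\xi_m^{\pm1}]$ acts on $\sN_b$. The action of $\mathcal{Z}_n$ on $\sN_b$ factors through $\bigotimes_i\mathcal{Z}_{r_i}$, hence through $R$. Each $\chi_i$ is the cone of an endomorphism $e_i=\xi_i-\mathrm{const}$ of $\sN_{z_i}$, and it is torsion. By Step~1, the radical of $\mm R$ is $(e_1,\dots,e_m)$. Moreover $\Theta_0(P_{b^\circ})\sim\chi_1*\cdots*\chi_m$ is a shift of the Koszul complex
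$$\Pi=\Kos(e_1,\dots,e_m)\otimes_R\sN_b,$$
which lies in degrees $[-m,0]$. Here we use that a commutative cube whose vertices lie in the heart of a $t$-structure is determined by its edges.

Every torsion object $X\in\langle\sN_b\rangle$ lies in $\langle\Pi\rangle$. Indeed, for large $k$ it is a summand of $X\otimes\Kos(a_1^k,\dots,a_n^k)$, which lies in the category generated by $\Kos(a_1^k,\dots,a_n^k)\otimes_R\sN_b$. This last Koszul complex over $R$ has cohomology of finite length supported at $(e_1,\dots,e_m)$, so it lies in $\langle\Kos(e_1,\dots,e_m)\rangle$.

Let $X$ and $c$ be as in b), and put $V=H^c(i_b^!X)$. It is unipotent by 2.3. So the space $\Hom(\sN_b,V)=\Ext^c(\sN_b,X)$ is nonzero. The ideal $\mm$ acts nilpotently on it, hence so do the $e_i$. Some nonzero element is therefore killed by all the $e_i$, and gives a nonzero map $H^0(\Pi)\to V$. The composite
$$\Pi\to H^0(\Pi)\to V\to i_b^!X[c]$$
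is nonzero on cohomology. Thus $\Ext^c(\Pi,X)\neq0$.

Apply this to $X=\Pi$. By Lemma~\ref{L:ell} we have $\Ext^{<0}(\Pi,\Pi)=0$, so $\Pi$ lies in degree $0$ and is a quotient of $\sN_b$. By (\ref{E:young}) it is a direct sum of representations $\Pi_\q$ with $\Theta_0(L_\q)=\Pi_\q[-s_b]$, for a single integer $s_b$. They form an orthonormal family. We have now proved a) and b).

It remains to see that the $\Pi_\q$ are irreducible. The heart of the $t$-structure which they define consists of representations, so this $t$-structure is induced from the standard one. Being cyclic, $\Pi_\q$ has an irreducible quotient $\pi$, which lies in $\langle\sN_b\rangle$. The ring $\mathcal{Z}_n$ acts on $\pi$ by scalars, and the nonzero map $\Pi_\q\to\pi$ shows that $\pi$ is torsion. By a), $\pi$ is an iterated extension of some $\Pi_{\q'}$, hence equal to one of them. Orthonormality gives $\q'=\q$.

\vspace{.05in}
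\textit{Step 3.} We prove the assumption of Step~2 by induction on the rank of a primitive vector $z$. Put $X=\Theta_0(P_z)$. We first show that $X\in\langle\sN_z\rangle$. In rank one this was seen in 4.2. Otherwise let $b=(x,y)$ be the Farey pair of $z$. Step~2 applies to $b$ by induction. By Lemma~\ref{L:farey} and Proposition~\ref{P:products},
$$X\in\langle\sN_x*\sN_y,\;\sN_y*\sN_x\rangle\subset\langle\sN_z,\sN_b\rangle.$$
So there is a triangle $X'\to X\to X''$ with $X'=j_!j^*X\in\langle\sN_z\rangle$ and $X''\in\langle\sN_b\rangle$, and
$$\Ext^*(X,X'')=\Ext^*(X'',X'').$$
This shows that $X''$ is torsion. By a), it lies in $\langle\Theta_0(L_b)\rangle$. But $\Ext^*(P_z,L_b)=0$, so both displayed groups vanish and $X''=0$.

We have $\End(X)=\Lambda$ and $\Ext^{<0}(X,X)=0$. The cohomology of $X$ is finitely generated over $\Lambda[\varpi^{\pm1}]$, where $\varpi$ is a uniformizer of $F$, and $\varpi$ acts on $X$ by a scalar. So the cohomology is finite-dimensional. Its constituents are unramified characters. As $X$ is indecomposable, Lemma~\ref{L:rep}~i) shows that they are all equal to one character $\chi$. Map the top cohomology of $X$ onto $\chi$, and embed $\chi$ in the bottom cohomology. This gives a nonzero self-map of $X$ of degree $\leq0$, which must be an isomorphism. Hence $X\sim\chi$.
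\end{proof}

An object $A\in\A_\a$ has a finite filtration with quotients $i_{b!}i_b^*A$. By the proposition, $\Theta_0$ sends the quotient for $b$ into $D(G_b)$. Hence $\Theta_0$ commutes with $i_{b!}i_b^*$, and
\begin{equation}\label{E:mult}
[H^{k+s_b}(i_b^*\Theta_0A):\Pi_\q]=[\mathcal{H}^k(i_b^*A):\LL_\q].
\end{equation}
No other irreducible representation occurs in these stalks.

Let $U$ be a finite open set, let $\q$ have type $b\in U$, and put $A=(i_{b*}\LL_\q)|_{\B^U}$. This object lies in $\A_\a$ by 1.3. It is right orthogonal to the $L_{\q'}$ of every other type $b'\in U$. So Proposition~\ref{P:strata}~b) gives $i_{b'}^!\Theta_0A=0$ for these $b'$, that is,
\begin{equation}\label{E:star}
\Theta_0\big((i_{b*}\LL_\q)|_{\B^U}\big)\simeq(i_{b*}\Pi_\q)|_{\Bun^U}[-s_b].
\end{equation}

\para{5.2.} We now identify the shifts and the representations. A character $\chi$ of $F^\times$ defines, through the determinant, a local system $\underline\chi$ of rank one on $\Bun_\a$.

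\begin{prop}\label{P:labels}
For each $\a$ there is an unramified character $\chi$ such that, for every HN type $b$ of weight $\a$ and every $\p$ of type $b$, we have $s_b=s_{(\a)}$ and $\Pi_\p\simeq\underline\chi\otimes\pi_\p$.
\end{prop}

\begin{proof}
\textit{Step 1. The open stratum.} By Lemmas~\ref{L:ell} and~\ref{L:rep}~i), the $\Pi_\q$ of a given type are summands of a single principal series $\Ind\,\psi$. For $b=(\a)$ we have $\dim\Ext^1(\Pi_{(\a)},\Pi_{(\a)})=2$. By Lemma~\ref{L:rep}~ii), $\psi$ is invariant, so it is the restriction of some $\underline\chi$. By counting, the $\Pi_\q$ of type $(\a)$ are the $\underline\chi\otimes\pi_\q$ in some order. Let $\q_0$ be the path with $\Pi_{\q_0}=j^*\underline\chi$.

\vspace{.05in}
\textit{Step 2. The shifts.} Shift $\Theta_0$ in weight $\a$ so that $s_{(\a)}=0$. Choose $U$ containing $b$ and the type $b_0$ of Lemma~\ref{L:link}. For $\q$ of type $(\a)$, equations (\ref{E:mult}) and (\ref{E:star}) give
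$$H^{k+s_b}(i_b^*j_*\Pi_\q)\neq0\iff\mathcal{H}^k(i_b^*j_*\LL_\q)\neq0.$$
The left side fails for $k+s_b<0$, and the right side fails for $k<0$. For $\q=(\a)$ the right side holds with $k=0$, so $s_b\geq0$. The semistable locus of $\Bun_\a$ is dense, so $\underline\chi$ embeds in $H^0(j_*j^*\underline\chi)$. For $\q=\q_0$ the left side therefore holds with $k+s_b=0$, and $s_b\leq0$. Hence $s_b=0$.

The same argument has two further consequences. First, $\mathcal{H}^0(i_{b_0}^*j_*\LL_{\q_0})\neq0$, so $\q_0=(\a)$ by Lemma~\ref{L:link}. Since $\a$ was arbitrary, \textit{$\Pi_{(x)}$ is an unramified character for every $x\in\ZZ$}. Second, $i_b^*\underline\chi$ is one of the $\Pi_\q$ of type $b$. By the first sentence of Step~1, we get $\Pi_\p\simeq\underline\chi\otimes\pi_{\sigma(\p)}$ for a permutation $\sigma$ of the paths of type $b$.

\vspace{.05in}
\textit{Step 3. The labels.} Let $\p=(x_1,\dots,x_k)$ have type $b$, and shift the product so that $\sN_{x_1}*\cdots*\sN_{x_k}=\sN_b$. Let $\sN_{x_j}\to\Pi^j$ and $\sN_b\to\Pi$ be the surjections found in Step~2 of Proposition~\ref{P:strata}, for the types $(x_j)$ and $b$. By associativity the second is the product of the first ones.

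The character $\chi_j=\Pi_{(x_j)}$ is a summand of $\Pi^j$. So $\chi_1*\cdots*\chi_k$ is a summand of $\Pi$, and the product of the maps $\sN_{x_j}\to\chi_j$ is surjective. Each of these maps factors through $\sM_{x_j}$, because $\chi_j$ is trivial on $K_{x_j}$. We obtain a surjection of representations
$$\sM_{x_1}*\cdots*\sM_{x_k}\to\chi_1*\cdots*\chi_k\sim\Theta_0(P_\p).$$
By (\ref{E:young}) the target has $\Pi_\p$ as a summand. So the source is nonzero, and it is $\sM_\p$ by Proposition~\ref{P:products}~iii). Thus $\Pi_\p$ has a nonzero $K_\p$-fixed vector. By (\ref{E:Kfixed}), $\sigma(\p)$ dominates $\p$. A permutation of a finite poset which has this property for every $\p$ is the identity.
\end{proof}

\section{Intersection cohomology of Newton strata}

\para{6.1.} Define $\Theta=\underline\chi^{-1}\otimes\Theta_0[s_{(\a)}]$, with $\chi$ as in Proposition~\ref{P:labels}.

\begin{theo}\label{T:main}
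The exact functor $\Theta:\A_\a\to\prod_\mathfrak{U}D(\Bun_\a,\Lambda_\kappa)$ is fully faithful and commutes with every $i_{b!}i_b^*$. For each finite open set $U$ and each $\p$ of type $b\in U$,
$$\Theta(L_\p)\simeq i_{b!}\pi_\p,\qquad\Theta\big((i_{b*}\LL_\p)|_{\B^U}\big)\simeq(i_{b*}\pi_\p)|_{\Bun^U},\qquad\Theta(\mathbb{P}_\p|_{\B^U})\simeq\IC_\p|_{\Bun^U}.$$
\end{theo}
\begin{proof}
Only full faithfulness and the last formula remain to be proved. Suppose that $\Theta$ kills a morphism $u:A\to B$ with cone $C$. Then $\Theta C\simeq\Theta B\oplus\Theta A[1]$. Since $\Theta$ preserves dimensions,
$$\dim\Hom(A,C)=\dim\Hom(A,B)+\dim\Hom(A,A[1]).$$
The long exact sequence forces $\Hom(A,A)\to\Hom(A,B)$ to vanish, so $u=0$. Thus $\Theta$ is faithful, and it is full by equality of dimensions.

Put $X=\Theta(\mathbb{P}_\p|_{\B^U})$. By Theorem~\ref{T:S}, for $b'\in U$ we have
\begin{equation}\label{E:final}
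i_{b'}^*X\simeq\bigoplus_{\q\text{ of type }b'}\bigoplus_k\pi_\q[k-d_{b'}]^{\oplus a^k_{\p,\q}}.
\end{equation}
So $i_b^*X=\pi_\p[-d_b]$, all other strata in the support of $X$ are more unstable than $b$, and $i_{b'}^*X$ lies in degrees $<d_{b'}$ for $b'\neq b$. For $\q$ of type $b'\neq b$, the costalk condition for $\mathbb{P}_\p$ gives $\Ext^c(L_\q,\mathbb{P}_\p)=0$ when $c\leq d_{b'}$. By Proposition~\ref{P:strata}~b), $i_{b'}^!X$ lies in degrees $>d_{b'}$. Hence $X$ is the intermediate extension of $\pi_\p$ on $\Bun^U$.
\end{proof}

\begin{cor}\label{C:main}
Let $U$ be a finite open set of HN types. There is an integer $\ell_0(U)$ such that the following hold for all $\ell>\ell_0(U)$, all $F$ with $q\equiv1\pmod\ell$, and all paths $\p,\q$ with types in $U$.
\begin{enumerate}
\item[i)] The stalks of $\IC_\p$ on $\Bun^U$ are given by the right side of (\ref{E:final}).
\item[ii)] $\dim\Ext^k_{\Bun^U}(\IC_\p,\IC_\q)=\dim\Ext^k_{\B^U}(\mathbb{P}_\p,\mathbb{P}_\q)$ for all $k$.
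\end{enumerate}
\end{cor}
\begin{proof}
Otherwise there is a sequence of counterexamples $(\ell_\kappa,F_\kappa)$ with $\ell_\kappa\to\infty$. Only finitely many paths are involved. Applying Theorem~\ref{T:main} and Proposition~\ref{P:patch}~ii) to this sequence, we find that i) and ii) hold for almost all $\kappa$. This is a contradiction.
\end{proof}

Part i) is the theorem of the introduction. Part ii) with $\p=(\a)$ says that the closures of corresponding strata in $\Bun^U$ and $\B^U$ have the same intersection Betti numbers.

\para{6.2.} By \cite[6.4]{S}, we have $\tilde\daleth_{\gamma\p,\gamma\q}=\tilde\daleth_{\p,\q}$ for every $\gamma\in SL(2,\Z)$ which keeps the segments of $\p$ and $\q$ in $\ZZ$. Such an element also preserves codimensions.

\begin{cor}\label{C:sl2}
Let $\gamma,\p,\q$ be as above, with $\q$ of type $b'$. If $\ell$ is large enough and $q\equiv1\pmod\ell$, then for all $k$
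$$[H^k(i_{b'}^*\IC_\p):\pi_\q]=[H^k(i_{\gamma b'}^*\IC_{\gamma\p}):\pi_{\gamma\q}].$$
\end{cor}

\noindent\textbf{Example.} Take $a<c$, $\p=((1,a),(1,c))$ and $\q=((1,a-k),(1,c+k))$. On $E$, the stack of bundles with an invertible subsheaf of degree $c$ is a semismall resolution of the closure of $\B^\p$. Its fibre over the stratum $\q$, of codimension $2k$, is $\mathrm{Sym}^kE$. So $\tilde\daleth_{\p,\q}(\nu,1)$ is the difference of the Poincar\'e polynomials of $\mathrm{Sym}^kE$ and $\mathrm{Sym}^{k-1}E$. It equals $2\nu+\nu^2$ for $k=1$ and $\nu^{2k-2}(1+\nu)^2$ for $k\geq2$.

For large $\ell$ dividing $q-1$, these polynomials therefore give the stalk at $\O(a-k)\oplus\O(c+k)$ of the intersection complex of the stratum of $\O(a)\oplus\O(c)$ in $\Bun_2$. Now take $(a,c,k)=(1,2,1)$ and $\gamma(r,d)=(r+d,d)$. We find that the intersection complex of the stratum of $\O(1/2)\oplus\O(2/3)$ in $\Bun_5$ has stalk $\Lambda[-1]\oplus\Lambda^{\oplus2}[-2]$ at $\O\oplus\O(3/4)$.

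\end{document}
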